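# Riemann–Zariski and cdh cohomology of regular schemes, without resolution of singularities

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every regular Noetherian scheme has the same structure-sheaf cohomology as its Riemann–Zariski space. We also prove that cdh sheafification does not change the value of a finitary localizing invariant on a finite-dimensional regular scheme. It follows that Zariski and cdh cohomology agree for $\mathcal O$ on all regular Noetherian schemes, and for $\Omega^j$ on those of characteristic $p$. Applications include purity and homotopy invariance of tame cohomology, and acyclicity of $\mathcal O^+$ on polydiscs. The proofs replace resolution of singularities by dévissage over the local rings of Temkin's Riemann–Zariski spaces.

## 1. Introduction

All schemes are quasi-compact and quasi-separated, and all blow-ups are in ideals of finite type. Call a scheme *nonsingular* if it is regular and Noetherian, or smooth over a valuation ring.

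Let $X$ be integral and let $U\subset X$ be a non-empty quasi-compact open. Temkin's relative Riemann–Zariski space $\mathrm{RZ}_U(X)$ is the limit, as a locally ringed space, of the $U$-admissible blow-ups of $X$ [Te]. The classical space $\mathrm{RZ}(X)$ is the limit of these over all $U$.

Resolution of singularities predicts that passing to such limits does not change the cohomology of a regular scheme. We prove this unconditionally.

### Results

**Theorem A.** *Let $X$ be integral and let $U\subset W\subset X$ be non-empty quasi-compact opens. Assume either that $X$ is Noetherian and $W$ is regular, or that $X$ is flat and finitely presented over a valuation ring over which $W$ is smooth. Then for $r\colon \mathrm{RZ}_U(X)\to \mathrm{RZ}_W(X)$ the map $\mathcal O\to Rr_*\mathcal O$ is an isomorphism. The same holds with $\mathrm{RZ}(X)$ in place of $\mathrm{RZ}_U(X)$.*

For nonsingular $X$, taking $W=X$ gives
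$$H^i(X,\mathcal O_X)\cong\varinjlim_Y H^i(Y,\mathcal O_Y),$$
where $Y$ runs over the $U$-admissible blow-ups. So if $X$ is affine, every class of positive degree on a blow-up dies on a further blow-up.

**Theorem B.** *Let $E$ be a spectrum-valued localizing invariant of $\Lambda$-linear stable $\infty$-categories that preserves filtered colimits, where $\Lambda$ is a commutative ring. Let $X$ be a $\Lambda$-scheme that is regular Noetherian of finite dimension, or smooth over a valuation ring of finite rank. Then $E(X)\to (L_{\rm cdh}E)(X)$ is an equivalence.*

Examples are Hochschild homology, cyclic homology and THH.

**Theorem C.** *Let $X$ be nonsingular.*

1. *$H^i(X,\mathcal O)\cong H^i_{\rm cdh}(X,\mathcal O)$ for all $i$.*
2. *If $X$ is an $\mathbb F_p$-scheme, then $H^i(X,\Omega^j)\cong H^i_{\rm cdh}(X,\Omega^j)$ for all $i,j$, where $\Omega^j=\Omega^j_{-/\mathbb F_p}$.*

**Corollary D.**

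1. *Let $S$ be a Noetherian $\mathbb F_p$-scheme, $X$ a regular separated $S$-scheme of finite type, and $U\subset X$ a dense open. Then Hübner's tame cohomology satisfies*
$$H^i_t(\mathrm{Spa}(U,S),\mathbb Z/p^n)\cong H^i_t(\mathrm{Spa}(X,S),\mathbb Z/p^n)\cong H^i_t(\mathrm{Spa}(\mathbb A^1_X,S),\mathbb Z/p^n).$$
2. *Let $K$ be a complete non-archimedean field and $\mathfrak X$ an admissible formal $\mathcal O_K$-scheme. Assume that $\mathfrak X$ is smooth, or that $K$ is discretely valued and $\mathfrak X$ is regular. Then $H^i(\mathfrak X,\mathcal O)\cong H^i(\mathfrak X_\eta,\mathcal O^+)$ in the analytic topology. In particular, $\mathcal O^+$ is acyclic on closed unit polydiscs.*
3. *Let $X$ be a smooth proper geometrically integral variety over a field $k$ of characteristic $p$. Then every birational $k$-automorphism of $X$ acts quasi-unipotently on $H^i(X,\mathcal O_X)$.*

### Previous results

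Chatzistamatiou and Rülling [CR] proved $Rf_*\mathcal O_Y=\mathcal O_X$ for projective birational $f\colon Y\to X$ when *both* schemes are excellent and regular. To deduce Theorem A from this one needs cofinally many regular models. These are available in characteristic zero (Hironaka) and in dimension at most three (Cossart–Piltant). Hübner [Hü] proved the corresponding acyclicity statement, and Corollary D(1), assuming resolution.

Merici, Rülling and Saito [MRS] proved Corollary D(3) in dimension at most three. They use the theorem of Bartenwerfer and van der Put that the sheaves $\{|f|<s\}$ are acyclic on polydiscs. They note that the vanishing results they need are not known for $\mathcal O^+$.

For smooth varieties in characteristic zero, Theorems B and C follow from resolution; see [CHSW]. In characteristic $p$, Geisser [Ge] treated $\Omega^j$ assuming resolution. The unconditional results known to me are:

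- degree $i=0$ of Theorem C for smooth varieties [HKK, HK];
- the analogue of Theorem C for $\Omega^j_{\log}$, by Bachmann, Elmanto and Morrow (see [EM, §1]);
- Theorem B for $K$-theory [Ci, KST], and its consequence for TC.

Forms of resolution over fields of positive characteristic have recently been announced [Hu, Ti]. I have not verified them and do not use them. Theorems A, B and C(1) also cover mixed characteristic, ramified or not, and require no excellence hypothesis.

### Method

Temkin proves his stable modification theorem [Te, §2.3] in two moves. He solves the problem over the semi-valuation rings that are the stalks of $\mathrm{RZ}_U$, and then globalizes by quasi-compactness. In §2 we use this method to cut a torsion sheaf into pieces that are flat over Cartier divisors.

In §3 we apply this to the difference between the derived fibre product of two blow-ups and its diagonal. Comparing a correspondence with the diagonal is the strategy of Chatzistamatiou and Rülling. The dévissage lets us carry it out on singular blow-ups.

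In §4, dévissage over valuation rings shows that $K$-theoretic correspondences satisfy Theorem B. The general case follows by a retract argument, inspired by Suslin and Voevodsky's use of transfers.

## 2. Dévissage after an admissible blow-up

We use the following standard facts.

**(F1)** On a smooth $T$-scheme, a finitely presented sheaf that is flat over $T$ is perfect.

**(F2)** On a scheme of finite type over a valuation ring $V$, a $V$-flat sheaf of finite type is finitely presented [RG, I.3.4.6]. In particular, flat $V$-schemes of finite type are finitely presented and have coherent structure sheaf. Together with (F1), this shows that on any nonsingular scheme the structure sheaf is coherent and every coherent sheaf is perfect.

**(F3)** A sheaf of finite type on $\mathbb P^n_T$ that is flat and finitely presented over a quasi-compact open $W\subset T$ has flat, finitely presented strict transform after a $W$-admissible blow-up [RG, I.5.2.2]. Admissible blow-ups are stable under composition and extend from quasi-compact opens.

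**(F4)** The space $\mathrm{RZ}_U(T)$ is spectral, and its $\mathcal O$-cohomology is the colimit of that of the blow-ups. Each stalk $\mathcal O$ is a *semi-valuation ring* [Te, Prop. 2.2.1]. That is, it has a prime $\mathfrak m$ such that $\mathfrak m\mathcal O_{\mathfrak m}=\mathfrak m$ and $V=\mathcal O/\mathfrak m$ is a valuation ring. Moreover, $\mathcal O_{\mathfrak m}$ is a local ring of $U$. For $c\notin\mathfrak m$ we thus have $\mathfrak m\subset c\mathcal O$ and $\mathcal O/c=V/c$.

The next lemma is a version of the "flattening sequences" in Gabber and Ramero's *Foundations for almost ring theory*.

**Lemma 2.1.** *Let $V$ be a valuation ring and $H$ a finitely presented sheaf on $\mathbb P^n_V$ killed by $\pi\neq0$. There are $c_1,\dots,c_r\in V$ such that, with $a_k=c_1\cdots c_k$ and $a_0=1$, we have $a_r\mid\pi$, $a_rH=0$, and $a_{k-1}H/a_kH$ is flat over $V/c_k$ for each $k$.*

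*Proof.* Let $v$ be the valuation and $\kappa$ the residue field. Write $H=\widetilde M$, where $M$ is a finitely presented graded $V[x_0,\dots,x_n]$-module killed by $\pi$. Each graded piece of $M$ is a finite direct sum of modules $V/a$, with $a$ a non-unit dividing $\pi$. Let $\Sigma(M)$ be the set of all values $v(a)$ that occur.

It suffices to prove that $\Sigma(M)$ is finite. We can then take $a_1,\dots,a_r$ to represent its elements in increasing order.

First, $\Sigma(M)$ has no infinite increasing sequence. Let $N_a$ be the image of $\{z\in M: az=0\}$ in the Noetherian $\kappa[x_0,\dots,x_n]$-module $M\otimes_V\kappa$. In each degree, the dimension of $N_a$ is the number of summands $V/b$ with $v(b)\le v(a)$. So $N_a$ increases strictly as $v(a)$ increases in $\Sigma(M)$.

Second, $\Sigma(M)$ has a least element if $M\ne0$. Let $\mathfrak a$ be the union of the ideals $(a)$ with $v(a)\in\Sigma(M)$. Then $M/\mathfrak aM$ is free over $V/\mathfrak a=\varinjlim V/a$. Flatness of finitely presented modules descends to a finite stage of a filtered colimit [EGA IV, 11.2.6]. So $M/cM$ is flat over $V/c$ for some $c$ with $v(c)\in\Sigma(M)$. For every summand $V/b$, the non-zero module $V/(b,c)$ is then flat over $V/c$, which forces $c\mid b$.

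Finally, $cM$ is finitely presented by (F2), and $\Sigma(cM)$ is a translate of $\Sigma(M)\setminus\{v(c)\}$. Repeating the second step lists the elements of $\Sigma(M)$ in increasing order. By the first step this process stops. ∎

Let $T$ be integral and $U\subset T$ a non-empty quasi-compact open. A *chain* is a sequence $\mathcal O_T=J_0\supset J_1\supset\dots\supset J_r$ of invertible ideals that are trivial on $U$. Let $D_k$ be the effective Cartier divisor with ideal $J_kJ_{k-1}^{-1}$. A sheaf $H$ on $\mathbb P^n_T$ is *adapted* to the chain if $J_rH=0$ and each $J_{k-1}H/J_kH$ is finitely presented and flat over $D_k$.

We need two observations.

**(a)** Let $G$ be finitely presented on $\mathbb P^n_D$ and flat over an effective Cartier divisor $D\subset T$. Then $G$ is perfect on $\mathbb P^n_T$ by (F1). If $g\colon T'\to T$ is dominant with $T'$ integral, then $Lg^*\mathcal O_D=g^*\mathcal O_D$, so $Lg^*G=g^*G$. Hence an adapted sheaf $H$ is perfect, $Lg^*H=g^*H$, and $g^*H$ is adapted to the pulled-back chain.

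**(b)** An adapted sheaf remains adapted when further ideals are inserted in the chain. Indeed, let $G$ be flat over $A/cd$, with $c,d$ non-zero-divisors. Then $G/cG$ is flat over $A/c$, and $cG\cong G/dG$ is flat over $A/d$.

**Proposition 2.2.** *Let $H$ be a finitely presented sheaf on $\mathbb P^n_T$ that vanishes over $U$. After a $U$-admissible blow-up of $T$, the pullback of $H$ is adapted to a chain.*

*Proof.* Some ideal of finite type, trivial on $U$, kills $H$. After blowing it up we may assume it is an invertible ideal $I$.

*Over a stalk.* Fix a point of $\mathrm{RZ}_U(T)$, with $\mathcal O,\mathfrak m,V$ as in (F4). A local generator $\pi$ of $I$ is not in $\mathfrak m$, so $H_{\mathcal O}$ is a sheaf on $\mathbb P^n_V$ killed by $\pi\ne0$. Apply Lemma 2.1 and lift the $c_k$ to $\mathcal O$. By (F4), the conclusions of the lemma hold over $\mathcal O$.

*Spreading out.* Write $\mathcal O=\varinjlim A$, where $\operatorname{Spec}A$ runs over affine neighbourhoods of the images of our point in the admissible blow-ups. For large $A$ we have $c_k\in A$ and $a_r\mid\pi$ in $A$. In particular the $c_k$ are invertible over $U$.

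Suppose inductively that $H_{k-1}=a_{k-1}H_A$ is finitely presented and that its formation commutes with extensions of domains $A\subset A'$. By [EGA IV, 11.2.6], after enlarging $A$ the quotient $H_{k-1}/c_kH_{k-1}$ is flat over $A/c_k$. By (a), this quotient is perfect and has no higher Tor with any such $A'$. Therefore $H_k=c_kH_{k-1}$ is also finitely presented and commutes with these extensions. At the end, $H_r=0$ for large $A$. So $H_A$ is adapted to the chain $(a_k)$.

*Globalizing.* By quasi-compactness of $\mathrm{RZ}_U(T)$, we may now assume that $T$ has a finite cover by quasi-compact opens, on each of which $H$ is adapted to a chain. Extend all the ideals in these chains to ideals $I_1,\dots,I_N$ of finite type on $T$, trivial on $U$. Blow up all $I_s$ and all $I_s+I_t$. The $I_s$ become invertible and locally totally ordered. Put
$$J_k=\sum_{|S|=k}\ \bigcap_{s\in S}I_s\qquad(1\le k\le N).$$
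Locally, $J_k$ is the $k$-th largest of the $I_s$. So the $J_k$ form a global chain that locally refines the given chains. Conclude by (a) and (b). ∎

## 3. Proof of Theorem A

### Kernels

Let $X=\operatorname{Spec}R$ and let $Y\subset\mathbb P^n_X$ be a closed subscheme. For an $X$-scheme $T$, let $S_T=Y\times^L_XT$ be the derived fibre product. It has projections $p$ to $Y$ and $q$ to $T$, and a closed immersion $j\colon S_T\to\mathbb P^n_T$. Functors between derived categories are derived. Put
$$\mathcal C_Y(T)=\{M\in D_{qc}(S_T): j_*M\text{ is perfect}\},\qquad \Phi_M=q_*(p^*(-)\otimes M).$$

The category $\mathrm{Perf}(Y)$ is generated by the sheaves $\mathcal O(m)$. By Beilinson's resolution, $j_*M$ is perfect if and only if all $\Phi_M(\mathcal O(m))$ are perfect. Colimit-preserving $R$-linear functors $D_{qc}(Y)\to D_{qc}(T)$ correspond to kernels on $S_T$ [BFN, Thm. 1.2]. So $M\mapsto\Phi_M$ is an equivalence
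$$\mathcal C_Y(T)\simeq \mathrm{Fun}_R^{\rm ex}(\mathrm{Perf}(Y),\mathrm{Perf}(T)),\tag{1}$$
compatible with pullback in $T$.

The heart of $D_{qc}(S_T)$ consists of the quasi-coherent sheaves on the ordinary fibre product $Y\times_XT$. The functor $j_*$ is $t$-exact and conservative.

### Hochschild homology

Let $\mathrm{HH}$ denote derived Hochschild homology over $\mathbb Z$. It is a localizing invariant. In particular, the map $\mathrm{HH}_*(Y)\to\mathrm{HH}_*(T)$ induced by $\Phi_M$ depends only on $[M]\in K_0(\mathcal C_Y(T))$, and is additive in this class.

For a ring $A$, the complex $\mathrm{HH}(A)$ is connective with $\pi_0=A$. There are natural maps $A\to \mathrm{HH}(A)\to A$ whose composite is the identity. Zariski descent gives natural maps
$$R\Gamma(T,\mathcal O)\xrightarrow{\ \iota\ }\mathrm{HH}(T)\xrightarrow{\ \rho\ }R\Gamma(T,\mathcal O),\qquad\rho\iota=\mathrm{id}.\tag{2}$$

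**Lemma 3.1.** *If $i\colon D\to T$ is an effective Cartier divisor on a separated scheme, then $\rho\circ i_*\colon \mathrm{HH}(D)\to R\Gamma(T,\mathcal O)$ is zero.*

*Proof.* The map factors through the limit of the natural transformation $\mathrm{HH}(D\cap Q)\to\mathcal O(Q)$, where $Q$ runs over the affine opens of $T$. The source of this transformation is connective and the target is discrete, so it is null if it vanishes on $\pi_0$. By naturality, each element of its image on $\pi_0$ vanishes on $Q\setminus D$. Such an element is zero because $D$ is Cartier. ∎

### Decomposing the diagonal

**Proposition 3.2.** *In the setting of Theorem A, assume $X$ is affine. Let $Y\to X$ be a $U$-admissible blow-up. There are a $W$-admissible blow-up $X_1$ of $X$, and a $U$-admissible blow-up $T$ of $X$ with $X$-maps $g\colon T\to Y$ and $h\colon T\to X_1$, such that for all $i$*
$$g^*H^i(Y,\mathcal O)\subset h^*H^i(X_1,\mathcal O).$$

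*Proof.* Embed $Y$ in $\mathbb P^n_X$.

*Step 1: a kernel over $X_1$.* By coherence, $\mathcal O_Y$ has a resolution $F_\bullet$ by vector bundles on $\mathbb P^n_X$. Since $W$ is nonsingular, the syzygy $G=\operatorname{im}(F_{e+1}\to F_e)$ is locally free on $\mathbb P^n_W$ for some $e\geq 0$.

By (F3), choose $X_1$ such that the strict transform $G_1$ of $G$ is finitely presented and flat over $X_1$. It is perfect by (F1). The map $G_1\to F_{e,X_1}$ is injective, because it is injective over $W$ and $G_1$ has no sections supported off $W$. Put
$$M_1=\tau^{\ge-e}\mathcal O_{S_{X_1}}.$$
Then $j_*M_1$ is represented by $[G_1\to F_{e,X_1}\to\dots\to F_{0,X_1}]$, so $M_1\in\mathcal C_Y(X_1)$.

*Step 2: comparison with the graph.* Let $T$ be a $U$-admissible blow-up dominating $Y$ and $X_1$. Let $M\in\mathcal C_Y(T)$ be the pullback of $M_1$, so that $\Phi_M=h^*\Phi_{M_1}$.

The graph $\Gamma$ of $g$ is a section of $S_T\to T$. It is also a section of $\mathbb P^n_T\to T$, so $\mathcal O_\Gamma\in\mathcal C_Y(T)$. We have $\Phi_{\mathcal O_\Gamma}=g^*$.

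The complex $M$ lies in degrees $\le0$, and $\mathcal H^0(M)=\mathcal O_{Y\times_XT}$. This gives a map $M\to\mathcal O_\Gamma$, which is an isomorphism over $U$. Its fibre $N\in\mathcal C_Y(T)$ vanishes over $U$.

*Step 3: dévissage of $N$.* Suppose $j_*N$ has Tor-amplitude in $[a,b]$. The sheaf $\mathcal H^b(N)$ is finitely presented on $\mathbb P^n_T$ and commutes with pullback. By Proposition 2.2, after blowing up $T$ it is adapted to a chain. By (a), the truncation $\tau^{<b}N$ then lies in $\mathcal C_Y(T)$, and its formation commutes with further blow-ups.

Repeat this with $\mathcal H^{b-1}$, and so on. No pullback of $N$ has cohomology below degree $a$. So after finitely many blow-ups, every cohomology sheaf of $N$ is adapted to some chain.

The filtration of such a sheaf $H$ by the $J_kH$ is a filtration by $\mathcal O_{Y\times_XT}$-submodules. Hence
$$[\mathcal O_\Gamma]=[M]+\sum_\nu\pm[G_\nu]\qquad\text{in }K_0(\mathcal C_Y(T)).$$
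Here each $G_\nu$ is a sheaf on $Y\times_XD_\nu$ for an effective Cartier divisor $i_\nu\colon D_\nu\to T$. It is finitely presented on $\mathbb P^n_{D_\nu}$ and flat over $D_\nu$. By (F1), it defines an object of $\mathcal C_Y(D_\nu)$. So $\Phi_{G_\nu}$ factors as
$$\mathrm{Perf}(Y)\to\mathrm{Perf}(D_\nu)\xrightarrow{\ i_{\nu*}\ }\mathrm{Perf}(T).$$

*Step 4: conclusion.* Let $\beta\in H^i(Y,\mathcal O)$. Let the relation in $K_0$ act on $\iota\beta\in \mathrm{HH}_{-i}(Y)$, and apply $\rho$. The terms $G_\nu$ contribute zero by Lemma 3.1. We obtain
$$g^*\beta=h^*\big(\rho\,\Phi_{M_1}(\iota\beta)\big).\qquad∎$$

*Proof of Theorem A.* Let $Q$ be a non-empty affine open in a $W$-admissible blow-up of $X$. Its preimages in the two spaces are $\mathrm{RZ}_{W\cap Q}(Q)$ and $\mathrm{RZ}_{U\cap Q}(Q)$. The former sets form a basis of $\mathrm{RZ}_W(X)$. By Proposition 3.2 applied to $Q$, the map
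$$H^i(\mathrm{RZ}_{W\cap Q}(Q),\mathcal O)\to H^i(\mathrm{RZ}_{U\cap Q}(Q),\mathcal O)$$
is surjective.

Sheafifying shows that $R^ir_*\mathcal O=0$ for $i>0$ and that $\mathcal O\to r_*\mathcal O$ is surjective. The latter map is injective because all sections lie in the function field. The statement for $\mathrm{RZ}(X)$ follows by taking the colimit over $U$. ∎

## 4. Proof of Theorem B

Work over a base of finite valuative dimension. The schemes in Theorem B are of this kind. A presheaf of spectra is *finitary* if it turns cofiltered limits of schemes with affine transition maps into colimits. Finitary presheaves are the same as presheaves on finitely presented schemes over the base. Write $L=L_{\rm cdh}$. We use the following results.

**(C1)** A finitary presheaf is a cdh sheaf if and only if it vanishes on $\emptyset$ and sends Nisnevich squares and abstract blow-up squares to cartesian squares. The abstract blow-up squares need not be finitely presented [EHIK, §2.1]. In particular, $L$ commutes with objectwise colimits.

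**(C2)** The cdh cohomological dimension is at most the valuative dimension, and Postnikov towers converge. Henselian valuation rings form a conservative family of points [EHIK, Thm. B and §2]. Valuative dimension is preserved by blow-ups of integral schemes in non-zero ideals, and drops on nowhere dense closed subschemes of such schemes. For integral $Y$ it equals $\dim\mathrm{RZ}(Y)$.

**(C3)** A sheaf of spectra with zero stalks is zero on a spectral space of finite Krull dimension. The same holds on the Nisnevich site of a scheme of finite Krull dimension [CM, §3].

For a finitary Nisnevich sheaf $F$, put $\Psi_F=\operatorname{cofib}(F\to LF)$.

**Lemma 4.1.** *Let $Y$ be integral and of finite type over the base, and let $Z\subset Y$ be closed. As $Y'$ runs over the blow-ups of $Y$ in non-zero ideals,*
$$\varinjlim\Psi_F\big((Y'\times_YZ)_{\rm red}\big)=0.$$
*In particular, $\varinjlim \Psi_F(Y')=0$.*

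*Proof.* The henselian local rings of étale schemes over a valuation ring are henselian valuation rings. So $\Psi_F$ vanishes on valuation rings of finite rank, by (C2) and (C3).

The colimit in the lemma is the spectrum of global sections of a sheaf on the preimage of $Z$ in $\mathrm{RZ}(Y)$. Its stalks have the form $\Psi_F(V/\mathfrak q)$, where $V$ is a local ring of $\mathrm{RZ}(Y)$ and $\mathfrak q$ is a proper radical ideal, hence a prime. These stalks vanish, so (C3) applies. ∎

By Zariski descent, we may assume in Theorem B that $X=\operatorname{Spec}R$. Let $\mathcal P$ be the category of $X$-schemes admitting a closed immersion into some $\mathbb P^n_X$. Their underlying spaces are Noetherian. Let $\mathcal P^{\rm fp}$ be the subcategory of finitely presented ones. Call a presheaf on $\mathcal P$ *excisive* if it vanishes on $\emptyset$ and sends abstract blow-up squares to cartesian squares.

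**Lemma 4.2.** *Let $F$ be a finitary Nisnevich sheaf on $X$-schemes, and let $G$ be excisive on $\mathcal P$. Then every map $F|_{\mathcal P}\to G$ extends uniquely to $(LF)|_{\mathcal P}$.*

*Proof.* Write $h_S$ for the suspension spectrum of the presheaf represented by $S\in\mathcal P$. Let $\mathcal N$ be the localizing subcategory generated by $h_\emptyset$ and by the total cofibres of $h$ applied to abstract blow-up squares. Its right orthogonal consists of the excisive presheaves. So it suffices to show that $\Psi_F|_{\mathcal P}\in\mathcal N$.

Choose a cofibre sequence $\Psi'\to\Psi_F|_{\mathcal P}\to\Psi''$ with $\Psi'\in\mathcal N$ and $\Psi''$ excisive. We show that $\Psi''=0$.

For integral $Y\in\mathcal P$, consider the functor $P\mapsto\varinjlim P(Y')$ on presheaves, with $Y'$ as in Lemma 4.1. It preserves colimits. It sends $h_S$ to $\Sigma^\infty_+S(k(Y))$, because a rational map to $S$ extends to a blow-up. An abstract blow-up square gives, on points with values in a field, a pushout of sets along an injection. So the functor kills $\mathcal N$. By Lemma 4.1, it follows that $\varinjlim\Psi''(Y')=0$.

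Now we prove $\Psi''(Y)=0$ by induction on valuative dimension. Excision for nil-immersions and closed covers reduces us to integral $Y$. For a blow-up $Y'\to Y$, the centre and its preimage have smaller valuative dimension. So $\Psi''(Y)\simeq\Psi''(Y')$ for all $Y'$, and therefore $\Psi''(Y)=0$. ∎

For $Y\in\mathcal P^{\rm fp}$, define a presheaf on all $X$-schemes using connective $K$-theory:
$$\mathcal K_Y(T)=K^{\rm cn}\big(\mathrm{Fun}^{\rm ex}_R(\mathrm{Perf}(Y),\mathrm{Perf}(T))\big).$$
It is covariant in $Y$. By (1) it equals $K^{\rm cn}(\mathcal C_Y(T))$.

**Proposition 4.3.** *The presheaf $\mathcal K_Y$ is finitary, and $\mathcal K_Y(X)\to L\mathcal K_Y(X)$ is an equivalence.*

*Proof.* *Finitariness.* It suffices to show that $\mathcal C_Y$ is finitary. By Zariski descent we may take $T=\operatorname{Spec}A$ and work on an affine open $\operatorname{Spec}B\subset\mathbb P^n_X$, where $Y$ has ring $C$. Put $B_A=B\otimes_RA$ and $C_A=C\otimes_R^LA$. Since $X$ is nonsingular, $C_A$ is a perfect $B_A$-module. Hence a $C_A$-module is almost perfect if and only if it is almost perfect over $B_A$.

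Let $\mathrm{Mod}^b$ denote the compact objects among connective $b$-truncated modules. This construction commutes with filtered colimits of connective rings [Lu, §4.5]. The category of $C_A$-modules that are perfect over $B_A$, of homological Tor-amplitude in $[0,b]$, is
$$\mathrm{Mod}^b(C_A)\times_{\mathrm{Mod}^b(B_A)}\mathrm{Perf}^{[0,b]}(B_A).$$
All three terms commute with filtered colimits in $A$. Taking shifts and letting $b$ grow proves the claim.

*Dévissage.* Put $Y_T=Y\times_XT$ and
$$KH_Y(T)=\operatorname{fib}\big(KH(\mathbb P^n_T)\to KH(\mathbb P^n_T\setminus Y_T)\big).$$
This is a finitary cdh sheaf, by cdh descent for homotopy $K$-theory [Ci]. The functor
$$j_*\colon\mathcal C_Y(T)\to\mathrm{Perf}(\mathbb P^n_T\text{ on }Y_T)$$
induces a natural map $\mathcal K_Y\to KH_Y$. We claim that this map is an equivalence on every nonsingular $T$.

For such $T$, both categories have bounded $t$-structures by (F2). The first heart consists of the coherent sheaves on $Y_T$. The second consists of the coherent sheaves on $\mathbb P^n_T$ supported on $Y_T$. Each sheaf of the second kind has a finite filtration by powers of the ideal of $Y_T$. So $j_*$ is an equivalence on $K^{\rm cn}$, by the theorem of the heart [Ba] and Quillen's dévissage.

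The negative $K$-groups of $\mathrm{Perf}(\mathbb P^n_T\text{ on }Y_T)$ vanish by Bass's formula. Indeed, coherent sheaves with support over $Y_T$ extend from $\mathbb P^n_T\times\mathbb G_m^r$ to $\mathbb P^n_T\times\mathbb A^1\times\mathbb G_m^{r-1}$, and the extensions are perfect. Finally, $K=KH$ on nonsingular schemes. This is Quillen's theorem in the regular case. Over a valuation ring it is the same theorem for stably coherent rings over which finitely presented modules are perfect [AMM, §2]. This proves the claim.

The claim for valuation rings gives $L\mathcal K_Y\simeq KH_Y$, by (C2). The claim for $T=X$ then finishes the proof. ∎

*Proof of Theorem B.* The presheaf $T\mapsto E(T)$ is a finitary Nisnevich sheaf.

The invariant $E$ factors through the symmetric monoidal category of additive motives over $R$, in which the unit corepresents $K^{\rm cn}$ [BGT, HSS]. Evaluation of functors therefore gives maps
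$$\Sigma^\infty_+\mathrm{Hom}_X(T,Y)\to\mathcal K_Y(T)\to\mathrm{map}(E(Y),E(T)).\tag{3}$$
They are natural in $Y$ and $T$, and their composite is the functoriality of $E$.

Form the coend
$$\widetilde E(T)=\int^{Y\in\mathcal P^{\rm fp}}E(Y)\otimes\mathcal K_Y(T).$$
It is built from the presheaves $\mathcal K_Y$ by colimits and shifts. By Proposition 4.3 and (C1), it is finitary and
$$\widetilde E(X)\xrightarrow{\ \sim\ }L\widetilde E(X).\tag{4}$$

The second map in (3) gives $\mu\colon\widetilde E\to E$ on all $X$-schemes. For $T\in\mathcal P$ we have
$$E(T)=\int^{Y\in\mathcal P^{\rm fp}}E(Y)\otimes\Sigma^\infty_+\mathrm{Hom}_X(T,Y).$$
For finitely presented $T$ this is the Yoneda lemma. A general $T\in\mathcal P$ is a cofiltered intersection of finitely presented closed subschemes of some $\mathbb P^n_X$, and both sides are finitary. So the first map in (3) gives $u\colon E|_{\mathcal P}\to\widetilde E|_{\mathcal P}$ with $\mu u\simeq\mathrm{id}$.

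By Lemma 4.2, the composite $E|_{\mathcal P}\to\widetilde E|_{\mathcal P}\to(L\widetilde E)|_{\mathcal P}$ extends to a map $\bar u\colon (LE)|_{\mathcal P}\to(L\widetilde E)|_{\mathcal P}$. Uniqueness in the same lemma gives $L\mu\circ\bar u\simeq\mathrm{id}$. Evaluating at $X$ shows that $E(X)\to LE(X)$ is a retract of the equivalence (4). ∎

## 5. Proof of Theorem C

The assertions are Zariski local and pass to cofiltered limits with affine transition maps. A valuation ring is a filtered union of valuation rings of finite rank. So we may assume that $X$ is as in Theorem B.

Part (1) then follows from Theorem B, because $R\Gamma(-,\mathcal O)$ is a retract of $\mathrm{HH}$ by (2).

For part (2), Popescu's theorem writes a regular $\mathbb F_p$-algebra as a filtered colimit of smooth ones. So it suffices to treat smooth schemes over a valuation ring $V\supset\mathbb F_p$ of finite rank. Put $F=R\Gamma(-,\Omega^j)$. This is a finitary Nisnevich sheaf with $LF=R\Gamma_{\rm cdh}(-,\Omega^j)$.

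We begin with a smooth affine $C/V$ of relative dimension one. We may assume $C$ is integral.

**Step 1: $H^i_{\rm cdh}(C,\Omega^j)=0$ for $i\ge2$.** We use induction on the rank of $V$. Rank zero is covered by (C2).

Otherwise, let $\mathfrak p$ be the prime of height one and put $Z=C\otimes_VV/\mathfrak p$. Every blow-up $Y\to C$ in a non-zero ideal is an isomorphism over the regular curve $C\setminus Z$. Let $Z_Y$ be the reduced preimage of $Z$. By (C1) and Lemma 4.1,
$$\operatorname{fib}\big(LF(C)\to LF(Z)\big)\simeq\varinjlim_Y\operatorname{fib}\big(F(Y)\to F(Z_Y)\big)\simeq\varinjlim_YR\Gamma\big(Y,\ker(\Omega^j_Y\twoheadrightarrow\Omega^j_{Z_Y})\big).$$

The fibres of $Y$ over $V$ have dimension at most one [EGA IV, 14.3.10]. So $Y$ is proper over the affine scheme $C$ with fibres of dimension at most one. The right side therefore has no cohomology above degree one. The same holds for $LF(Z)$ by induction.

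**Step 2: the theorem for $C$.** For a valuation ring over $\mathbb F_p$, the cotangent complex over $\mathbb F_p$ is a flat module in degree zero [GR, Thm. 6.5.8(ii), Cor. 6.5.21]. The same follows for its smooth algebras. The Hochschild–Kostant–Rosenberg map $\Omega^j\to\mathrm{HH}_j(-/\mathbb F_p)$ is thus an isomorphism for all these rings.

In particular, the cdh homotopy sheaves of $\mathrm{HH}(-/\mathbb F_p)$ are the sheafifications of the $\Omega^j$, with $\Omega^j=0$ for $j<0$. By Step 1, the descent spectral sequence reduces to exact sequences
$$0\to H^1_{\rm cdh}(C,\Omega^{j+1})\to\pi_jL\mathrm{HH}(C/\mathbb F_p)\to H^0_{\rm cdh}(C,\Omega^j)\to0\qquad(j\in\mathbb Z).$$

By Theorem B, the middle group is $\Omega^j(C)$. This is a flat $\mathcal O(C)$-module, so it injects into $\Omega^j$ of the function field. That field is a point of the cdh topology, so the right-hand map is injective. Hence it is bijective, and all the groups $H^1_{\rm cdh}$ vanish.

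By passing to limits, the result holds for smooth curves over valuation rings of any rank.

**Step 3: higher dimension.** We use induction on the relative dimension $n$ of $X/V$. The case $n=1$ is Step 2. It implies the case $n=0$, since $X$ is a retract of $\mathbb A^1_X$.

For $n\ge2$, we may assume that $X$ is affine and smooth of relative dimension one over $S=\mathbb A^{n-1}_V$. On $S$-schemes, consider
$$G(T)=\Gamma(X\times_ST,\Omega^j),\qquad G'(T)=R\Gamma_{\rm cdh}(X\times_ST,\Omega^j).$$
Then $G'$ is a finitary cdh sheaf, and $G\to G'$ is an equivalence on valuation rings by Step 2. So $R\Gamma_{\rm cdh}(X,\Omega^j)=R\Gamma_{\rm cdh}(S,G)$.

For affine $T$, smoothness gives a natural exact sequence
$$0\to\Omega^j(T)\otimes_{\mathcal O(S)}\mathcal O(X)\to G(T)\to\Omega^{j-1}(T)\otimes_{\mathcal O(S)}\Omega^1_{X/S}(X)\to0.$$
The modules $\mathcal O(X)$ and $\Omega^1_{X/S}(X)$ are flat over $\mathcal O(S)$, so they are filtered colimits of finite free modules. By the induction hypothesis for $S$, the cdh cohomology on $S$ of each outer term is its value at $S$, placed in degree zero. The same then holds for $G$, and $G(S)=\Omega^j(X)$. ∎

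## 6. Proof of Corollary D

**(1)** We use two results of [Hü] that do not depend on resolution. On a Noetherian discretely ringed adic space of characteristic $p$, the Artin–Schreier sequence
$$0\to\mathbb Z/p\to\mathcal O^+\to\mathcal O^+\to0$$
is exact in the tame topology. Moreover, the tame cohomology of $\mathcal O^+$ equals its cohomology on the underlying topological space. By induction on $n$, it therefore suffices to prove both isomorphisms for the topological cohomology of $\mathcal O^+$.

We may assume that $X$ is integral. Choose an integral compactification $\bar X$ over $S$, so that $\mathrm{Spa}(X,S)=\mathrm{Spa}(X,\bar X)$.

By [Te, §3.3 and Cor. 3.4.7], $\mathrm{RZ}_X(\bar X)$ is a subspace of $\mathrm{Spa}(X,\bar X)$, with a continuous retraction that sends each point to a specialization. Direct image along such a retraction is restriction to the subspace. So it is exact, and it sends $\mathcal O^+$ to $\mathcal O$ by (F4). Theorem A with $W=X$ now gives
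$$H^i(\mathrm{Spa}(X,S),\mathcal O^+)=H^i(\mathrm{RZ}_X(\bar X),\mathcal O)=H^i(\mathrm{RZ}(\bar X),\mathcal O).$$
The right side is unchanged when $X$ is replaced by $U$. This proves purity.

For homotopy invariance, consider $f\colon\mathrm{RZ}(\mathbb P^1_{\bar X})\to\mathrm{RZ}(\bar X)$. The stalk of $Rf_*\mathcal O$ at a valuation ring $V$ is $R\Gamma(\mathrm{RZ}(\mathbb P^1_V),\mathcal O)$. By Theorem A this equals $R\Gamma(\mathbb P^1_V,\mathcal O)=V$. So $Rf_*\mathcal O=\mathcal O$.

**(2)** Let $\pi$ be a pseudo-uniformizer. The assertion is local, so assume $\mathfrak X=\operatorname{Spf}\widehat A$ with $\operatorname{Spec}A$ integral, nonsingular and flat over $\mathcal O_K$. In the regular case, take $A=\widehat A$. In the smooth case, lift an étale chart.

The ringed space $(\mathfrak X_\eta,\mathcal O^+)$ is the limit of the admissible formal blow-ups of $\mathfrak X$ [FK, Ch. II]. These are the completions $\widehat Y$ of the blow-ups $Y$ of $\operatorname{Spec}A$ that are admissible for $\operatorname{Spec}A[1/\pi]$.

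The cone $C_Y$ of $A\to R\Gamma(Y,\mathcal O)$ is perfect by (F2), and it vanishes after inverting $\pi$. So it is killed by a power of $\pi$, and is derived $\pi$-complete. It is therefore also the cone of $\widehat A\to R\Gamma(\widehat Y,\mathcal O)$. By Theorem A, $\varinjlim C_Y=0$.

**(3)** We follow the lattice argument of [MRS], with Theorem A in place of resolution.

A birational automorphism $\varphi$ acts on $H^i(X,\mathcal O)=H^i(\mathrm{RZ}(X),\mathcal O)$. Explicitly, $\varphi^*\alpha$ is characterized by the equality $p_1^*\varphi^*\alpha=p_2^*\alpha$ on some modification of the closure of the graph. The action therefore commutes with extension of $k$. So we may assume that $k$ is finitely generated over $\mathbb F_p$.

Let $K$ be the completion of $k$ at a discrete valuation, with uniformizer $\pi$. Let $\mathcal X$ be an integral proper flat model of $X_K$ over $\mathcal O_K$. By Theorem A and the theorem on formal functions,
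$$H^i(\mathrm{RZ}(\mathcal X),\mathcal O)=H^i(\mathrm{RZ}_{X_K}(\mathcal X),\mathcal O)=H^i(X_K^{\rm ad},\mathcal O^+).$$
The map $\varphi$ acts on the left side, compatibly with its action on $H^i(X_K,\mathcal O)$.

On a smooth affinoid, the higher cohomology of the sheaf $\{|f|<1\}$ is killed by a power of $\pi$, by Bartenwerfer's theorem (recalled in [MRS, Introduction]). The same follows for $\mathcal O^+$, because multiplication by $\pi$ on $\mathcal O^+$ factors through that sheaf. Also, the ring of power-bounded functions on a reduced affinoid is bounded. Using a finite affine cover of the completion of $\mathcal X$, we see that the cokernel of
$$H^i(\mathcal X,\mathcal O)\to H^i(X_K^{\rm ad},\mathcal O^+)$$
is killed by a power of $\pi$.

Hence the image of $H^i(X_K^{\rm ad},\mathcal O^+)$ in $H^i(X_K,\mathcal O)$ is a $\varphi$-stable lattice. So the coefficients of the characteristic polynomial of $\varphi^*$ are integral at every discrete valuation of $k$. They are therefore algebraic over $\mathbb F_p$. Since $\varphi^*$ is invertible, its eigenvalues are roots of unity. ∎
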